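\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\cs}{\mathsf{c}}
\newcommand{\ms}{\mathsf{m}}
\newcommand{\Ks}{\mathsf{K}}
\newcommand{\As}{\mathsf{A}}
\newcommand{\Fs}{\mathsf{F}_N}
\newcommand{\Hs}{\mathsf{H}_N}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Gc}{\mathcal{G}}
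\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\vep}{\varepsilon}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\Kn}{\mathrm{Kn}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Av}{Av}

\title[Euler limit of the mean-field Riesz gas]{The mean-field limit of the strongly singular Riesz gas is a compressible fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider $N$ Newtonian particles on the torus of dimension $d\in\{2,3\}$, with the repulsive interaction $|x|^{-s}$ in the mean-field scaling and independent additive noise on the momenta. We show that for $d-1<s<d$ the large $N$ limit is not the Vlasov--Fokker--Planck equation. For arbitrary initial laws of bounded entropy and energy per particle, the local momentum distributions are asymptotically Maxwellian. For independent, locally Maxwellian data, chaos propagates at an algebraic rate, and the limit solves the full compressible Euler--Riesz system, with pressure and temperature. The rate is uniform in time for decaying solutions of the damped system. The noise may vanish like a small power of $N$, because local equilibrium is produced by the Hamiltonian collisions. The kinetic energy is the classical one up to a speed $\cs_N\gg\sqrt{\log N}$ and is modified above that speed.
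\end{abstract}
\maketitle

\section{Introduction}
\subsection{The problem}
We study the behavior as $N\to\infty$ of the second-order system
\begin{equation}\label{eq:SDE}
\begin{cases}
dx_i=v(p_i)\,dt,\\[2pt]
dp_i=-\displaystyle\frac1N\sum_{j\neq i}\nabla\g(x_i-x_j)\,dt-\gamma v(p_i)\,dt+\sqrt{2\sigma_N}\,dW_i,
\end{cases}\qquad 1\le i\le N,
\end{equation}
on $\T^d\times\R^d$. Here $\g$ is the periodic Riesz potential, which behaves like $|x|^{-s}$ at the origin, $\gamma\ge0$ is a friction coefficient, $\sigma_N\to\sigma\ge0$, and the $W_i$ are independent Brownian motions. For the moment, the reader may take $v(p)=p$. Replacing the sum by its average leads to the Vlasov--Fokker--Planck equation
\begin{equation}\label{eq:VFP}
\partial_tf+p\cdot\nabla_xf-(\nabla\g\ast\rho)\cdot\nabla_pf=\dv_p(\gamma pf+\sigma\nabla_pf),\qquad\rho=\int f\,dp.
\end{equation}
This equation makes sense for all $s<d$. The question is for which $s$ it describes the particles.

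For first-order dynamics, the formal limit is correct in the whole range $s<d$. Without noise, this was proved by the modulated-energy method \cite{Ser20,NRS22}. For gradient flows with noise, it was proved by the modulated-free-energy method \cite{BJW19}. Rosenzweig and Serfaty \cite{RS23} showed that decay of the limiting solution makes such estimates uniform in time when $0<s<d-2$, and periodic gradient flows with $d-2\le s<d$ were treated in \cite{CRS25}.

For second-order dynamics, Duerinckx and Serfaty \cite[Appendix]{Ser20} also reached every $s$ below $d$, but only at zero temperature, that is, for monokinetic data. At positive temperature, results were long limited to mild singularities \cite{HJ15}, and the Coulomb case has been reached only recently. We refer to \cite{BJS25,FW26,JW26} for systems with noise and to \cite{DJ26a,DJ26b,HL26} for systems without it. These developments suggest that the formal limit might again be correct for all $s<d$.

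We show that it is not, and we identify the true limit. For $d-1<s<d$, the one-particle distribution converges to the local Maxwellian
\begin{equation}\label{eq:M}
M^t(x,p)=\frac{\rho}{(2\pi\theta)^{d/2}}\exp\Big(-\frac{|p-u|^2}{2\theta}\Big),
\end{equation}
whose parameters solve the compressible Euler--Riesz system
\begin{equation}\label{eq:ER}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0,\\
\partial_tu+u\cdot\nabla u+\rho^{-1}\nabla(\rho\theta)=-\nabla\g\ast\rho-\gamma u,\\
\partial_t\theta+u\cdot\nabla\theta+\frac2d\theta\dv u=2(\sigma-\gamma\theta).
\end{cases}
\end{equation}
Thus the mean-field limit is a hydrodynamic limit. The case $\gamma=\sigma=0$ is included.

\subsection{Formal idea}
Two particles of relative speed one are deflected by an angle of order one if they pass within distance $N^{-1/s}$ of each other. The time between two such collisions of a given particle should therefore be
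\begin{equation}\label{eq:Kn}
\Kn\coloneqq N^{\frac{d-1}{s}-1},
\end{equation}
which tends to zero exactly when $s>d-1$. This count is known in the physics literature \cite{GJM10}; see also \cite{BDIV97} for $d=3$, $s=2$. To turn it into a proof, one needs some form of molecular chaos that persists through polynomially many collisions per particle.

We obtain it from the entropy dissipation. The noise is far too weak to drive the gas to local equilibrium, but it bounds the Fisher information in the momenta by $O(1/\sigma_N)$ per particle. Measure lengths and times in units of the interparticle distance, and let $\tau$ be a small power of $N$. Most particles move freely during a time $\tau$. Given the position $x_i$, the Fisher information with respect to the \emph{predicted position} $y_i=x_i+\tau p_i$ is then only $O(\sigma_N^{-1}\tau^{-2})$.

The values of $y_i$ that lead to a collision with particle $j$ form a thin tube around a curve, which has codimension $d-1\le2$. Up to a logarithm, $H^1$ functions have traces on such tubes. So the probability of the collision is the same as if the predicted positions were independent and locally uniform.

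This argument does not see the direction of time. It applies equally to the positions $x_i-\tau p_i$ reconstructed from a later time. We can therefore count the same collisions twice, once from their incoming momenta and once from their outgoing momenta, and both counts factorize. Their equality is a stationary Boltzmann equation for the local momentum distribution, whose only solutions are Maxwellians.

To pass to \eqref{eq:ER}, we add to the relative entropy with respect to $(M^t)^{\otimes N}$ a modulated energy weighted by the local inverse temperature. The most singular terms in the two time derivatives cancel. What remains consists of commutators, the traceless kinetic stress, and the kinetic heat flux. The collision identity makes the last two quadratic in the fluctuations, which closes a Gronwall inequality.

\subsection{Assumptions and main results}
Throughout, $d\in\{2,3\}$ and $d-1<s<d$. With $\mathsf p_t$ the heat kernel of the unit torus, let
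\begin{equation}\label{eq:g}
\g(x)\coloneqq c_{d,s}\int_0^\infty(\mathsf p_t(x)-1)\,t^{\frac{d-s}2-1}\,dt.
\end{equation}
This function is smooth away from the origin, and $c_{d,s}>0$ is chosen so that $\g-|x|^{-s}$ is smooth near the origin.

As is customary for Euler limits \cite{OVY93}, we impose a speed limit through the kinetic energy. Ours diverges with $N$. Fix a sequence $\cs=\cs_N$ with
\begin{equation}\label{eq:c}
\sqrt{\log N}\ll\cs_N\ll\log N.
\end{equation}
Fix also a smooth nonincreasing function $\varsigma$ with $\varsigma(q)=1$ for $q\le0$ and $\varsigma(q)=(1+q)^{-2}$ for $q\geq1$. In \eqref{eq:SDE}, we take
\begin{equation}\label{eq:phi}
v=\nabla\phi,\qquad\phi(p)=\sum_{k=1}^d\phi_1(p^k),\qquad\phi_1''(q)=\varsigma(|q|-\cs),\qquad\phi_1(0)=\phi_1'(0)=0.
\end{equation}
In particular, $v(p)=p$ for $|p|\le\cs$. Under the law $(M^t)^{\otimes N}$, the probability that even one particle feels the modification is smaller than every power of $1/N$.

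Let $F_N^t$ be the law of the solution of \eqref{eq:SDE} at time $t$, and let $F_{N,k}^t$ be its $k$-particle marginal. In both theorems, $\kappa$ is any number in $(0,\kappa_0]$, where $\kappa_0>0$ depends only on $d$ and $s$.

\begin{thm}\label{thm:main}
Let $\gamma,\sigma\geq0$. Set $\sigma_N=\sigma$ if $\sigma>0$, and $\sigma_N=N^{-\kappa}$ if $\sigma=0$. Let $(\rho,u,\theta)$ be a smooth solution of \eqref{eq:ER} on $[0,T]\times\T^d$ with $\rho,\theta>0$ and $\int\rho=1$, and let $F_N^0=(M^0)^{\otimes N}$.
\begin{enumerate}[(i)]
\item There is a constant $C$ such that for all large $N$ and all $1\le k\le N$,
\begin{equation}\label{eq:main}
\sup_{0\le t\le T}\big\|F_{N,k}^t-(M^t)^{\otimes k}\big\|_{L^1}\le C\sqrt k\,N^{-\kappa/4}.
\end{equation}
\item Suppose that $\gamma,\sigma>0$, that the solution is global, and that
\begin{equation}\label{eq:decay}
\sum_{n\geq0}\sup_{n\le t\le n+1}\big\|(\rho^t-1,\,u^t,\,\theta^t-\sigma/\gamma)\big\|_{C^3}<\infty.
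\end{equation}
Then \eqref{eq:main} holds with the supremum taken over all $t\geq0$.
\end{enumerate}
\end{thm}

The second result needs neither preparation of the data nor regularity of any limiting equation. Define the energy and the entropy by
\[
\Hs\coloneqq\sum_i\phi(p_i)+\frac1{2N}\sum_{i\neq j}\g(x_i-x_j),\qquad\Hc(F)\coloneqq\int F\log F.
\]
Let $L\coloneqq N^{1/d}$, and choose $R\in[N^\kappa,2N^\kappa]$ such that $L/R$ is an integer. Partition $\T^d$ into cubes $Q$ of side $R/L$, which we call \emph{cells}. A cell contains $R^d$ particles on average. Its momentum distribution is
\begin{equation}\label{eq:fQ}
f_Q^t\coloneqq R^{-d}\sum_{i:\,x_i^t\in Q}\delta_{p_i^t}.
\end{equation}
Let $\mathcal M$ be the set of Maxwellian measures on $\R^d$, including those of zero mass or zero temperature.

\begin{thm}\label{thm:loc}
Let $\gamma\geq0$ and $N^{-\kappa}\le\sigma_N\le C_0$. Assume only that $\Hc(F_N^0)\le C_0N$ and $\int\Hs\,dF_N^0\le C_0N$. Then for every $T<\infty$,
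\[
\lim_{N\to\infty}\int_0^T\sum_Q|Q|\,\E\min\big\{1,\dist_{\mathrm{BL}}(f_Q^t,\mathcal M)\big\}\,dt=0,
\]
where $\dist_{\mathrm{BL}}$ is the bounded-Lipschitz distance.
\end{thm}

\begin{remark}
By \eqref{eq:A0} below, the limit $M$ solves \eqref{eq:VFP} only if $\nabla\theta$ and the traceless symmetric part of $\nabla u$ vanish identically. For all other data in Theorem~\ref{thm:main}, convergence to \eqref{eq:VFP} fails on every initial time interval.
\end{remark}

\begin{remark}\label{rem:cut}
The system with $v(p)=p$ for all $p$ coincides with ours until the first time $T_N$ at which $\max_i|p_i|\geq\cs_N$. So its empirical measure at time $t$ converges in probability to $M^t$ on the event $\{t<T_N\}$. We do not prove that this event has probability tending to one.
\end{remark}

\begin{remark}
The operator $\nabla\g\ast{}$ has order less than one, so \eqref{eq:ER} has local smooth solutions for positive analytic data by the abstract Cauchy--Kovalevskaya theorem. Condition \eqref{eq:decay} is the behavior expected near equilibrium for a damped symmetrizable system. We take the solution as given and do not study \eqref{eq:ER} further.
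\end{remark}

\begin{remark}
We do not treat $\sigma_N=0$, dimensions $d\geq4$, or the initial layer created by non-Maxwellian data. Nor do we treat the threshold $s=d-1$, where \eqref{eq:Kn} suggests that a Boltzmann operator should be added to \eqref{eq:VFP}. We make no attempt to optimize $\kappa_0$.
\end{remark}

\subsection{Comparison with prior results}
The positive-temperature results quoted above all lead to Vlasov-type equations. In the range $s>d-1$, the closest result is the monokinetic theorem of \cite{Ser20}, whose limit is the pressureless case $\theta=0$ of \eqref{eq:ER}. In that case the Vlasov and Euler descriptions agree, which is why the threshold $s=d-1$ is invisible there.

The closest hydrodynamic result is that of Olla, Varadhan, and Yau \cite{OVY93}; see also \cite{FFL94}. They derive the compressible Euler equations for short-range potentials and bounded velocities. They add a conservative exchange of momenta whose intensity diverges on the macroscopic time scale, and this exchange is what enforces local equilibrium. Our noise is of order one or vanishes on that time scale, and it acts on each particle separately. Without the interaction, the particles would simply follow the linear kinetic Fokker--Planck equation. On the other hand, \cite{OVY93} treats dense fluids, whereas the mean-field scaling makes our gas locally dilute.

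Deng, Hani, and Ma \cite{DHM25} derive the Euler equations from hard spheres with no noise at all, by way of the Boltzmann equation. Their mean free path tends to zero extremely slowly. Here it is a power of $N$, and the interaction has infinite range.

Several of our tools are borrowed. The overall scheme is Yau's relative entropy method \cite{Yau91}. Its combination with a modulated energy is due to Bresch, Jabin, and Wang \cite{BJW19}. Uniformity in time through integrable Gronwall coefficients follows \cite{RS23}, and the balance between a large velocity cutoff and Gaussian tails appears in \cite{NY03}. Deducing molecular chaos from entropy dissipation is familiar for stochastic collision models; see, for example, \cite{Rez04}. Lemma~\ref{lem:mor} is a localized particle version of the bilinear virial identities of \cite{PV09}. The main additions here are the two-sided counting of Hamiltonian collisions in Section~\ref{sec:loc} and the treatment of a nonconstant temperature in the modulated energy.

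\subsection{Organization of the article}
Section~\ref{sec:dyn} collects the a priori bounds for \eqref{eq:SDE}. Section~\ref{sec:pre} contains two deterministic estimates. Section~\ref{sec:loc} proves the collision identity, Proposition~\ref{prop:coll}, and deduces Theorem~\ref{thm:loc}. Section~\ref{sec:ME} introduces the modulated free energy and proves the commutator estimate. Section~\ref{sec:ev} computes its evolution, and Section~\ref{sec:Gron} concludes the proof of Theorem~\ref{thm:main}.

\subsection{Notation}
Constants $C$ do not depend on $N$, and $N$ is always assumed large. We write $\jp{x}=(1+|x|^2)^{1/2}$ and $v_i=v(p_i)$. On a torus, $|x|$ is the distance to the origin. The traceless part of a matrix $S$ is $S^\circ$. Relative entropy is denoted by $\KL$. By the \emph{entropy inequality} we mean
\[
\int Y\,dP\le\KL(P|P')+\log\int e^Y\,dP'.
\]
The Fisher information in the momenta is $I(F)\coloneqq4\sum_i\int|\nabla_{p_i}\sqrt F|^2$.

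\section{$N$-particle dynamics}\label{sec:dyn}
We will use the following consequences of \eqref{eq:phi}:
\begin{equation}\label{eq:phiprop}
\begin{gathered}
|v(p)|\le\min\{|p|,2\cs\},\qquad C^{-1}\jp{q}^{-2}\le\phi_1''(q)\le1,\\
\phi(p)\geq C^{-1}|p|\min\{|p|,\cs\},\qquad|p|+|v(p)|^2\le C(1+\phi(p)).
\end{gathered}
\end{equation}
Write $Z^t=(x_i^t,p_i^t)_{i\le N}$.

\begin{lemma}\label{lem:wp}
If $F_N^0$ has finite entropy and finite mean energy, then \eqref{eq:SDE} has a unique global solution, and no two positions ever coincide. For $0\le t_0\le t_1$,
\begin{align}
\E\Hs(Z^{t_1})&=\E\Hs(Z^{t_0})+\int_{t_0}^{t_1}\E\sum_i\big(\sigma_N\Delta\phi(p_i)-\gamma|v_i|^2\big)\,dt,\label{eq:en}\\
\Hc(F_N^{t_1})+\sigma_N\int_{t_0}^{t_1}I(F_N^t)\,dt&\le\Hc(F_N^{t_0})+\gamma\int_{t_0}^{t_1}\E\sum_i\Delta\phi(p_i)\,dt.\label{eq:ent}
\end{align}
Moreover, let $W$ denote the increments of the Brownian motions on $[t_0,t_1]$, and let $\mathbb W$ be their law. Then
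\begin{equation}\label{eq:mi}
\E\,\KL\big(\mathrm{Law}(W\,|\,Z^{t_1})\,\big|\,\mathbb W\big)\le\Hc(F_N^{t_0})-\Hc(F_N^{t_1})+\gamma dN(t_1-t_0).
\end{equation}
\end{lemma}
\begin{proof}
By It\^o's formula, $\Hs$ has bounded drift and diffusion coefficients along a local solution. It therefore stays finite on bounded time intervals, which gives global existence and \eqref{eq:en}.

If $\g$ is smoothly truncated near the origin, then \eqref{eq:ent} is the usual entropy balance for a Fokker--Planck equation with smooth bounded drift. As the truncation is removed, the truncated process coincides with the original one with probability tending to one, and its energy remains bounded in mean. So \eqref{eq:ent} follows from the lower semicontinuity of $\Hc$ and $I$.

For a fixed path $W$, the system is an ODE in the variables $(x_i,p_i-\sqrt{2\sigma_N}W_i)$, with divergence $-\gamma\sum_i\Delta\phi(p_i)\geq-\gamma dN$. Its flow is injective where it is defined. Hence $(Z^{t_1},W)$ has a density $D$ with respect to $dZ\otimes\mathbb W$, and
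\[
D(Z^{t_1},W)\le e^{\gamma dN(t_1-t_0)}F_N^{t_0}(Z^{t_0}).
\]
The left-hand side of \eqref{eq:mi} equals $\E\log\big(D(Z^{t_1},W)/F_N^{t_1}(Z^{t_1})\big)$, and the claim follows.
\end{proof}

The potential $\g$ is bounded below. For each $a>0$, the entropy inequality gives $\Hc(F)\geq-a\int\sum_i\phi(p_i)\,dF-C_aN$. Under the assumptions of either theorem, Lemma~\ref{lem:wp} therefore yields
\begin{equation}\label{eq:apriori}
\sup_{t_0\le t\le t_0+1}\Big(\E\sum_i\phi(p_i)+\frac1N\E\sum_{i\neq j}|x_i-x_j|^{-s}+|\Hc(F_N^t)|\Big)+\sigma_N\int_{t_0}^{t_0+1}I(F_N^t)\,dt\le C_1N
\end{equation}
for all $t_0\in[0,T]$.

For a smooth vector field $Y$ that is bounded together with its derivatives, integration by parts gives
\begin{equation}\label{eq:fisher}
I(F)\geq\int(2\dv_pY-|Y|^2)\,dF.
\end{equation}
Suppose that $\gamma>0$ and $\sigma_N=\sigma>0$. Taking $Y=\frac\gamma\sigma(v_i)_i$ and using \eqref{eq:en} and \eqref{eq:ent}, we see that $\Hc(F_N^t)+\frac\gamma\sigma\E\Hs(Z^t)$ is nonincreasing. In that case, \eqref{eq:apriori} holds for all $t_0\geq0$ with a single constant $C_1$.

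\section{Scattering and trace estimates}\label{sec:pre}
\subsection{Two-body scattering}
Set $\Ks(x)\coloneqq-2\nabla|x|^{-s}$. For $|\zeta|\le4$ and $|e|=1$, let $X_0=X_{\zeta,e}$ be the solution of
\[
X_0(t)=\zeta+te+\int_{-\infty}^t(t-r)\Ks(X_0(r))\,dr.
\]
Since $s>1$, it is obtained by contraction on a half-line $(-\infty,-S_0]$, uniformly in $(\zeta,e)$. It extends to $\R$ by conservation of the energy $|\dot X_0|^2+4|X_0|^{-s}=1$. In particular, $|X_0|\geq1$ and
\[
\frac{d^2}{dt^2}|X_0|^2=2|\dot X_0|^2+4s|X_0|^{-s}\geq1.
\]
Because $|X_0(-S_0)|\le C$, the time of closest approach is bounded. It follows that
\begin{equation}\label{eq:X0}
|X_0(t)|\geq C^{-1}\jp{t}.
\end{equation}
The outgoing asymptote is $\zeta'+t\omega$, where
\[
\omega=\omega(\zeta,e)\coloneqq e+\int_\R\Ks(X_0)\,dt,\qquad\zeta'\coloneqq\zeta-\int_\R t\,\Ks(X_0)\,dt.
\]
By conservation of energy and angular momentum, $|\omega|=1$, and the two asymptotes are at the same distance from the origin. The direction $\omega$ depends on $\zeta$ only through its component $\zeta^\perp$ orthogonal to $e$.

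\begin{lemma}\label{lem:scat}
Let $\delta>0$ be small and $S\in[\delta^{-1/(s-1)},\infty]$. Suppose that on an interval $(-S,S')$,
\[
X(t)=\Gamma(t)+\int_{-S}^t(t-r)\Ks(X(r))\,dr,\qquad|\Gamma(t)-\zeta-te|\le\delta\jp{t},
\]
where the integral converges absolutely. Then, with $\Ks(X)$ set to zero before time $-S$,
\[
\int_{-\infty}^{S'}\jp{t}\,|\Ks(X)-\Ks(X_0)|\,dt\le C\delta.
\]
In particular, $\omega$ is Lipschitz in $(\zeta,e)$.
\end{lemma}
\begin{proof}
Let $h(t)$ be the last integral taken up to time $t$. By \eqref{eq:X0}, $h(-S)\le CS^{1-s}\le C\delta$. Also $|X-X_0|\le C\jp{t}(\delta+h)$. As long as $\delta+h$ is small, \eqref{eq:X0} gives $h'\le C\jp{t}^{-s}(\delta+h)$. Since $s>1$, Gronwall's lemma concludes. For the last assertion, take $S=S'=\infty$ and $X=X_{\tilde\zeta,\tilde e}$.
\end{proof}

Fix a smooth radial function $\psi\geq0$ with integral one that is positive exactly on the open unit ball. For momenta $p\neq p_*$, write $w=p-p_*$ and
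\[
p'(\zeta)\coloneqq\frac{p+p_*}2+\frac{|w|}2\,\omega\Big(\zeta,\frac w{|w|}\Big),\qquad p_*'(\zeta)\coloneqq p+p_*-p'(\zeta).
\]
Define the collision operator
\begin{equation}\label{eq:T}
\Tc\Xi(p,p_*)\coloneqq\int\psi(\zeta)\,\Xi\big(p'(\zeta),p_*'(\zeta)\big)\,d\zeta.
\end{equation}
It commutes with multiplication by functions of $(p+p_*,|w|)$, and it acts on $w/|w|$ in an $O(d)$-equivariant way. By the Funk--Hecke formula, for a spherical harmonic $Y_k$ of degree $k$,
\begin{equation}\label{eq:eig}
\Tc\big[Y_k(w/|w|)\big]=\lambda_kY_k(w/|w|),\qquad\lambda_k=\int\psi(\zeta)P_k(\omega\cdot e)\,d\zeta.
\end{equation}
Here $P_k$ is the Chebyshev ($d=2$) or Legendre ($d=3$) polynomial.

If $\zeta^\perp=0$, then $\omega=-e$. If $\zeta^\perp\neq0$, then $X_0\cdot\zeta^\perp$ is positive and strictly convex, so $\omega\cdot\zeta^\perp>0$. Thus $\omega\cdot e$ is continuous and nonconstant on the unit ball. For $k\geq1$, we have $P_k\le1$ on $[-1,1]$, with equality at finitely many points. Hence $\lambda_k<1$ for all $k\geq1$.

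\subsection{A trace inequality}
The next lemma is the reason for the restriction $d\le3$.

\begin{lemma}\label{lem:trace}
Let $Q\subset\R^d$ be a cube of side $R\geq2$, let $J$ be a finite set, $i\in J$, $0<\vep\le1$, and $D\geq1$. Let $0\le\Omega\le\vep^{1-d}$ be a function on $Q^J$. Assume that, for all values of the other variables, $\int_q\Omega\,dy_i\le Dr$ for every cube $q\subset Q$ of side $r\geq\vep$. Then for all measurable $0\le G\le\Omega$ and all $\Psi\in H^1(Q^J)$,
\[
\Big|\int_{Q^J}(G-\Av G)\Psi^2\Big|\le CDR\log^2(R/\vep)\big(\|\Psi\|_{L^2}\|\nabla\Psi\|_{L^2}+\|\nabla\Psi\|_{L^2}^2\big),
\]
where $\Av$ denotes the mean over $Q^J$.
\end{lemma}
\begin{proof}
Let $\Psi_k$ be the average of $\Psi$ in $y_i$ over the dyadic subcubes of side $r_k=2^{-k}R$. Stop at the index $k_0$ for which $\vep\le r_{k_0}<2\vep$. By Poincar\'e's inequality, for $k<k_0$,
\[
\int\Omega|\Psi_{k+1}-\Psi_k|^2\le CDr_k^{1-d}r_k^2\|\nabla\Psi\|_{L^2}^2\le CDR\|\nabla\Psi\|_{L^2}^2.
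\]
The same bound holds for $\Psi-\Psi_{k_0}$, because $\Omega\le\vep^{1-d}$. It also holds for $\Psi_0-\Av\Psi$, because the Poincar\'e constant of $Q^J$ does not depend on $J$. Summing the norms, we get
\[
\int(\Omega+D)|\Psi-\Av\Psi|^2\le CDR\log^2(R/\vep)\|\nabla\Psi\|_{L^2}^2.
\]
Since $\Av\Omega\le D$ and $G-\Av G$ has mean zero, the quantity to be estimated is at most
\[
\int(\Omega+D)\,|\Psi-\Av\Psi|\,\big(2|\Av\Psi|+|\Psi-\Av\Psi|\big).
\]
The Cauchy--Schwarz inequality concludes.
\end{proof}

\section{Local equilibrium}\label{sec:loc}
Fix $K\geq1$. A \emph{weight} is a function $\Theta$ from finite positive measures on $\R^d$ to $[0,1]$ that is $1$-Lipschitz for $\dist_{\mathrm{BL}}$ and vanishes on measures of mass at least $K$. A \emph{test function} is a function $\Xi(p,p_*)$ with $|\Xi|\le1$ and Lipschitz constant at most $R^2$, supported in
\[
\big\{|p|^2+|p_*|^2\le\cs^2/9,\ |w|\geq1/R\big\}.
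\]
We write
\[
U(f;\Xi)\coloneqq\Theta(f)\iint\Xi\,df\,df.
\]

\begin{prop}\label{prop:coll}
Assume \eqref{eq:apriori} and $N^{-\kappa}\le\sigma_N\le C_0$. Then
\[
\int_{t_0}^{t_0+1}\sum_Q|Q|\,\sup_{\Theta,\Xi}\big|\E\,U(f_Q^t;\Tc\Xi-\Xi)\big|\,dt\le\frac{C\cs}R,
\]
where the supremum is over all weights and test functions, and $C$ depends only on $d,s,\gamma,C_0,C_1,K$.
\end{prop}

There is a function $\Xi_0$ of $(|p|^2+|p_*|^2,|w|)$, with values in $[0,1]$ and Lipschitz constant $O(R)$, that equals one on the support of every test function and is supported in
\begin{equation}\label{eq:supp}
\big\{|p|^2+|p_*|^2\le\cs^2/8,\ |w|\geq1/(2R)\big\}.
\end{equation}
It satisfies $\Tc\Xi_0=\Xi_0$. By considering $\Xi_0\pm\Xi$, it suffices to bound $\E\,U(f_Q^t;\Tc\Xi-\Xi)$ \emph{from above} when $0\le\Xi\le2$, $\Xi$ is $2R^2$-Lipschitz, and $\Xi$ is supported in \eqref{eq:supp}. We fix such a $\Xi$ and a weight $\Theta$.

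\subsection{Microscopic variables}
Until the end of Section~\ref{ssec:count}, we multiply lengths and times by $L=N^{1/d}$. The torus then has side $L$, the cells have side $R$, and the time interval may be taken to be $[0,L]$. Define $\vep$ by $\vep^s=N^{s/d-1}$. The pair force is $O(\vep^s|x|^{-s-1})$, and for $|x|\le L/4$ it equals
\[
\tfrac12\vep^s\Ks(x)+O(\vep^sL^{-s-1}).
\]
The friction coefficient is $\gamma/L$. The noise on particle $k$ is a Brownian motion $B_k$ of variance $2\sigma_N/L$ per unit time. Note that $\Kn=\vep^{1-d}/L$.

We use the scales
\[
\tau\coloneqq R^A,\qquad n\coloneqq\tau^A,\qquad r_0\coloneqq n^{-A},\qquad r_1\coloneqq r_0^A,
\]
where $A$ is a large absolute constant. An exponent written $O(1)$ is bounded by an absolute constant that does not depend on $A$. Since $d-1<s<d$, the numbers $\vep$, $\vep^{s-1}$, $L^{-1}$, and $\Kn$ are negative powers of $N$. Once $A$ is fixed, we can therefore choose $\kappa_0$ so small that
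\begin{equation}\label{eq:scales}
\vep+\vep^{s-1}+L^{-1/3}+\Kn\le r_1^A.
\end{equation}

We call a nonnegative quantity depending on $(t,Q)$ \emph{negligible} if its average over $t\in[\tau,L-\tau]$ and over the cells is at most $C\cs/R$. We write $X\preceq Y$ if $X-Y$ is bounded above by a negligible quantity that does not depend on $\Theta$ or $\Xi$. The omitted times contribute $O(\tau/L)$, so our goal is
\begin{equation}\label{eq:goal}
\E\,U(f_Q^t;\Tc\Xi)\preceq\E\,U(f_Q^t;\Xi).
\end{equation}

Fix $(t,Q)$ and shift time so that $t=0$. Let $x_Q$ be the center of $Q$, and write $f^0=f_Q^0$. A superscript $\pm$ denotes a value at time $\pm\tau$. Define
\[
y_k^\pm\coloneqq x_k^\pm\mp\tau v_k^\pm,\qquad\Ic^\pm\coloneqq\{k:y_k^\pm\in Q\},\qquad\Jc^\pm\coloneqq\{k\in\Ic^\pm:|x_k^\pm-x_Q|\le\cs\tau/2\}.
\]
For $k\in\Jc^\pm$, we have $p_k^\pm=v_k^\pm=\pm(x_k^\pm-y_k^\pm)/\tau$. This is within $O(R/\tau)$ of $\bar p_k^\pm\coloneqq\pm(x_k^\pm-x_Q)/\tau$. For $k\in\Ic^\pm\setminus\Jc^\pm$, we set $\bar p_k^\pm\coloneqq p_k^\pm$. Such momenta are too large to occur in \eqref{eq:supp}. Finally, let
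\[
f^\pm\coloneqq R^{-d}\sum_{k\in\Ic^\pm}\delta_{\bar p_k^\pm},\qquad\indic^\pm\coloneqq\indic_{\#\Ic^\pm\le KR^d}.
\]

The \emph{frozen data} at time $\pm\tau$ consist of all positions, the set $\Jc^\pm$, and the momenta of the particles outside $\Jc^\pm$. They determine $f^\pm$. Given the frozen data, the remaining variables $(y_k^\pm)_{k\in\Jc^\pm}$ range over the full cube $Q^{\Jc^\pm}$. We write $\Av$ for the mean over this cube.

\subsection{Separation of the particles}
Let $\Nc\coloneqq\{k:|x_k^--x_Q|\le\tau^2\}$. For $k\in\Nc$, define the line
\[
\bar x_k(t)\coloneqq x_k^-+(t+\tau)v_k^-,\qquad|t|\le\tau.
\]
Let $\Gc$ be the event that the following four conditions hold.
\begin{enumerate}[(G1)]
\item $\sum_l\jp{x_l^--x_Q}^{-s-1}\le n$. In particular, $\#\Nc\le n^2$.
\item $|p_k^-|\le n$ for all $k\in\Nc$.
\item $|x_k^--x_l^-|\geq r_0$ for all distinct $k,l\in\Nc$.
\item $\dist(y_k^-,\partial Q)\geq r_1$ for all $k\in\Nc$, and $|\bar x_k-\bar x_l|\geq r_1$ on $[-\tau,\tau]$ for all distinct $k,l\in\Nc$.
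\end{enumerate}
Call $B_k$ \emph{small} if its oscillation on $[-\tau,\tau]$ is at most $L^{-1/3}$. Let $\Wc$ be the event that all the $B_k$ are small. We need two lemmas to show that $\Gc$ is likely.

\begin{lemma}\label{lem:miss}
Let $\Lambda:[0,2\tau]\to\R^d$ be $4\cs$-Lipschitz, with $|\Lambda(0)|\geq r_0$. Then the set of $h\in B(0,2\cs)$ for which $\min_t|\Lambda(t)+th|\le r_1$ has measure at most $r_0^{-O(1)}r_1$.
\end{lemma}
\begin{proof}
For such an $h$, there is a multiple $t'$ of $r_1/\cs$ with $r_0/(24\cs)\le t'\le2\tau$ and $|\Lambda(t')+t'h|\le7r_1$. So the set is covered by $C\cs\tau/r_1$ balls of radius $C\cs r_1/r_0$. Since $d\geq2$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:mor}
Let $\mathsf n(y)\coloneqq1+\sum_ke^{-|x_k-y|}$. Then
\[
\frac1L\int_0^L\E\sum_{k\neq l}\indic_{|x_k-x_l|\le r_0}\,(p_k^1-p_l^1)(v_k^1-v_l^1)\int_{B(x_k,1/2)}\frac{dy}{\mathsf n(y)}\,dt\le C\cs r_0N,
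\]
where the superscript $1$ denotes the first coordinate and time is not shifted.
\end{lemma}
\begin{proof}
Let $\chi\geq0$ be smooth, supported in $B(0,2)$, and equal to one on $B(0,1)$. Let $\mathsf a(q)=(r_0^2+q^2)^{1/2}$. Define
\[
V(x)\coloneqq\sum_l\int\frac{\chi(x-y)\chi(x_l-y)}{\mathsf n(y)}\,\mathsf a(x^1-x_l^1)\,dy,\qquad\Phi\coloneqq\sum_kp_k\cdot\nabla V(x_k).
\]
The ball $B(y,2)$ contains at most $C\mathsf n(y)$ particles, and $\mathsf a$ is convex and $1$-Lipschitz. Hence
\[
|\nabla V|\le C,\qquad\nabla^2V\geq-C,\qquad|\Phi|\le C\sum_k|p_k|.
\]

We apply It\^o's formula to $\Phi$, which is linear in the momenta. The noise contributes a martingale, and the friction contributes $O(\cs N)$. Symmetrize the interaction term in $k$ and $l$. Using the repulsive sign and $\nabla^2V\geq-C$ when $|x_k-x_l|\le1$, and $|\nabla V|\le C$ otherwise, we find that it is at least
\[
-C\vep^s\sum_{k\neq l}|x_k-x_l|^{-s}.
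\]
Its expectation is at least $-CN$ by \eqref{eq:apriori}.

Since $|\partial_t\mathsf n|\le2\cs\,\mathsf n$, the motion of the positions contributes
\[
\frac12\sum_{k,l}\mathsf a''(x_k^1-x_l^1)(p_k^1-p_l^1)(v_k^1-v_l^1)\int\frac{\chi(x_k-y)\chi(x_l-y)}{\mathsf n(y)}\,dy+O\Big(\cs\sum_k|p_k|\Big).
\]
Every term of the double sum is nonnegative, because $v^1=\phi_1'(p^1)$ is increasing in $p^1$. Also $\mathsf a''\geq1/(3r_0)$ on $[-r_0,r_0]$. It remains to integrate in time and to use $\E\sum_k|p_k|\le CN$.
\end{proof}

\begin{lemma}\label{lem:good}
The probability of the complement of $\Gc\cap\Wc$ is negligible.
\end{lemma}
\begin{proof}
A Gaussian tail bound gives $\Pb(\Wc^c)\le CN\exp(-L^{1/3}/(C\tau))$. Since $s+1>d$, the average over the cells of the sum in (G1) is at most $CR^d$. So (G1) fails with average probability at most $CR^d/n$.

For numbers $a_k\geq0$, the average over the cells of $\sum_{k\in\Nc}a_k$ is at most $C\tau^6N^{-1}\sum_ka_k$. Taking $a_k=|p_k^-|$ shows that (G2) fails with average probability at most $C\tau^6/n$.

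By the Sobolev inequality, $\int_EF\,dp_k\le C|E|^{1/d}\int_{\R^d}|\nabla_{p_k}F|\,dp_k$ for $E\subset\R^d$. By \eqref{eq:apriori}, the time average of $I(F_N^t)$ is at most $CRN$. Suppose that $E_k\subset\R^d$ has measure at most $\alpha$ and depends only on the positions and the other momenta at time $-\tau$. Then, on average over $(t,Q)$,
\begin{equation}\label{eq:section}
\Pb\big(p_k^-\in E_k\text{ for some }k\in\Nc\big)\le C\tau^6R^{1/2}\alpha^{1/d}.
\end{equation}

Now suppose that (G1) and (G2) hold and that $k,l$ violate (G3). Then $\mathsf n\le n^2$ on $B(x_k,1/2)$. If $|p_k^1-p_l^1|\geq r_0^{1/4}$, then by \eqref{eq:phiprop} this pair contributes at least $C^{-1}n^{-4}r_0^{1/2}$ to the sum in Lemma~\ref{lem:mor}. This case has average probability at most $n^{O(1)}r_0^{1/2}$. Otherwise, $p_k^-$ lies in a set of measure at most $n^{O(1)}r_0^{1/4}$, and \eqref{eq:section} applies.

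Finally, suppose that (G1)--(G3) hold and (G4) fails. By Lemma~\ref{lem:miss}, some $v_k^-$ lies in a set of measure at most $r_0^{-O(1)}r_1$. The Jacobian of $v$ is at least $n^{-O(1)}$ on $\{|p|\le n\}$. So \eqref{eq:section} applies with $\alpha=r_0^{-O(1)}r_1$.

For $A$ large, each of these bounds is at most $1/R$.
\end{proof}

\subsection{Molecular chaos before and after a collision}
For distinct $i,j\in\Jc^\pm$, let $w^\pm\coloneqq p_i^\pm-p_j^\pm$ and $a^\pm\coloneqq\vep|w^\pm|^{-2/s}$. The length $a^\pm$ is the range of a collision at this relative speed. On the set \eqref{eq:supp},
\[
\cs^{-2}\vep\le a^\pm\le4R^2\vep.
\]
With $B_{ij}=B_i-B_j$, extrapolate the relative position from time $\pm\tau$, ignoring all forces except the noise:
\[
z^\pm(t)\coloneqq x_i^\pm-x_j^\pm+\int_{\pm\tau}^t\big(w^\pm+B_{ij}(r)-B_{ij}(\pm\tau)\big)\,dr.
\]
We count collisions occurring at about the times $[1,2]$ by
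\begin{align*}
\Cc_{ij}^-&\coloneqq(a^-)^{-d}\int_1^2\psi(\zeta)\,\Xi\big(p'(\zeta),p_*'(\zeta)\big)\Big|_{\zeta=z^-(t)/a^-}\,dt,\qquad(p,p_*)=(p_i^-,p_j^-),\\
\Cc_{ij}^+&\coloneqq(a^+)^{-d}\int_{1-1/R}^{2+1/R}\psi\big(z^+(t)/a^+\big)\,dt\;\Xi(p_i^+,p_j^+).
\end{align*}
We also need the majorants
\[
\Omega_{ij}^\pm\coloneqq\vep^{1-d}\,\indic\Big\{|w^\pm|\geq\frac1{2R},\ \min_{[0,3]}|z^\pm|\le4R^2\vep\Big\}.
\]
All of these are set to zero unless $B_i$ and $B_j$ are small. We regard them as functions of the state at time $\pm\tau$ and of the noise. Write $\Xi^-=\Tc\Xi$ and $\Xi^+=\Xi$.

\begin{lemma}\label{lem:chaos}
Fix the noise.
\begin{enumerate}[(i)]
\item We have $\Cc_{ij}^\pm\le R^{O(1)}\Omega_{ij}^\pm$ and $\Av\Omega_{ij}^\pm\le R^{O(1)}$.
\item We have $\int_Q\Cc_{ij}^\pm\,dy_i\le\Xi^\pm(\bar p_i^\pm,\bar p_j^\pm)+C/R$. If $B_i,B_j$ are small and $\dist(y_j,\partial Q)\geq20\cs$, the integral is also at least $\Xi^\pm(\bar p_i^\pm,\bar p_j^\pm)-C/R$.
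\item For measurable functions $0\le G_{ij}\le R^{O(1)}\Omega_{ij}^\pm$ of the state, the quantity
\[
\Big|\int\indic^\pm\sum_{i\neq j\in\Jc^\pm}(G_{ij}-\Av G_{ij})\,dF_N^{\pm\tau}\Big|
\]
is bounded by a negligible quantity that depends neither on the $G_{ij}$ nor on the noise.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $B_i$ and $B_j$ are small. Fix the frozen data and $y_j$, and put $\bar w=\bar p_i^\pm-\bar p_j^\pm$, so that $|\bar w|\le\cs$. The path $z^\pm$ is affine in $y_i$:
\[
z^\pm(t)=(1\mp t/\tau)\big(y_i-\mathsf y(t)\big).
\]
Evaluating at $y_i=y_j$ shows that, on $[0,3]$,
\[
|\mathsf y-y_j|\le10\cs,\qquad\dot{\mathsf y}=-\bar w+O(\cs/\tau).
\]
If $\Omega_{ij}^\pm$ does not vanish identically, then $|\bar w|\geq1/(3R)$. The curve $\mathsf y$ then meets a ball of radius $r$ only within a time interval of length $CRr$. This gives the first bound in (i).

Moreover, $\Omega_{ij}^\pm$ is supported in the $8R^2\vep$-neighborhood of the curve. A cube of side $r\geq\vep$ meets this neighborhood in a set of volume at most $R^{O(1)}r\vep^{d-1}$. So $\Omega_{ij}^\pm$ satisfies the hypothesis of Lemma~\ref{lem:trace} with $D=R^{O(1)}$. This gives the second bound in (i).

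For (ii), consider the integrand of $\Cc_{ij}^\pm$ as a function of $(z^\pm,p_i,p_j)$. It is supported in $|z^\pm|\le4R^2\vep$ and is $R^{O(1)}\vep^{-d}$-Lipschitz in the momenta. Replacing the momenta by $\bar p_i^\pm,\bar p_j^\pm$ therefore changes $\int_Q\Cc_{ij}^\pm\,dy_i$ by at most $R^{O(1)}/\tau$. After this replacement, for each $t$ the integral over $y_i\in\R^d$ equals $(1\mp t/\tau)^{-d}\,\Xi^\pm(\bar p_i^\pm,\bar p_j^\pm)$. If $\dist(y_j,\partial Q)\geq20\cs$, the integrand is supported in $Q$. This proves (ii).

For (iii), apply Lemma~\ref{lem:trace} to $\Psi=(F_N^{\pm\tau})^{1/2}$ at fixed frozen data. Sum over the at most $K^2R^{2d}$ pairs and integrate over the frozen data. Since $|\nabla_{y_k}\Psi|=\tau^{-1}|\nabla_{p_k}\Psi|$, we obtain the bound
\[
\frac{R^{O(1)}}\tau(1+I_Q),\qquad I_Q\coloneqq4\int\sum_{k\in\Jc^\pm}|\nabla_{p_k}\Psi|^2.
\]
The sets $\Jc^\pm$ of different cells are disjoint, so $\sum_QI_Q\le I(F_N^{\pm\tau})$. The average of $I_Q$ is therefore at most $CR^{d+1}$, and the bound is negligible for $A$ large.
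\end{proof}

\subsection{The dynamics near one collision}
Let $i,j\in\Jc^-$. Suppose that $|w^-|\geq1/(2R)$ and that $|z^-|\le a^-$ somewhere on $[1,2]$. This is the case if $\Cc_{ij}^->0$. Let $t_*$ be the first such time in $[1,2]$, and put $\zeta=z^-(t_*)/a^-$. Let $(p_i',p_j')\coloneqq(p'(\zeta),p_*'(\zeta))$ be the corresponding outgoing momenta. We replace the lines of $i$ and $j$ by the broken lines
\begin{equation}\label{eq:broken}
\bar x_k(t)\coloneqq x_k^-+(t+\tau)p_k^-+(t-t_*)_+(p_k'-p_k^-),\qquad k\in\{i,j\}.
\end{equation}
Let $\Kc_{ij}$ be the event that $\dist(y_j^-,\partial Q)\geq20\cs$ and that (G4) holds for the modified family of paths, with no separation required between $i$ and $j$.

\begin{lemma}\label{lem:dyn}
Assume that $\mathrm{(G1)}$ and $\Wc$ hold.
\begin{enumerate}[(a)]
\item If $\mathrm{(G4)}$ holds, then $\Ic^-=\Ic^+=\{k:x_k(0)\in Q\}$, and $\bar p_k^\pm=p_k(0)+O(R/\tau)$ for $k$ in this set.
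\item If $\Cc_{ij}^->0$ and $\Kc_{ij}$ holds, then $\Ic^-=\Ic^+$ and $i,j\in\Jc^+$. Moreover, $\bar p_k^+=\bar p_k^-+O(R/\tau)$ for $k\in\Ic^-\setminus\{i,j\}$, and
\begin{equation}\label{eq:CC}
\Cc_{ij}^-\le\Cc_{ij}^++r_1\Omega_{ij}^-.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (b). The proof of (a) is the same without the distinguished pair.

Let $\mathcal B(t)$ be the closed ball of center $x_Q$ and radius $100\cs(2\tau-t)$. It shrinks faster than any particle moves, so no particle enters it. Particles that start within $10\cs\tau$ of $x_Q$ never leave it. These include all particles that belong to $\Ic^\pm$ or lie in $Q$ at time $0$.

Let $t^\sharp$ be the first time at which a particle $k$ in $\mathcal B(t)$ is within $r_1/2$ of another particle $l$, with $\{k,l\}\neq\{i,j\}$. Set $t^\sharp=\tau$ if there is no such time. Call \emph{residual force} the sum of the friction and of all interaction forces, except the terms $\pm\frac12\vep^s\Ks(x_i-x_j)$ between $i$ and $j$. Up to time $t^\sharp$, by (G1) and \eqref{eq:scales}, the residual force on a particle in $\mathcal B(t)$ is at most
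\begin{equation}\label{eq:res}
C\vep^s(n^2r_1^{-4}+n)+C\cs/L\le\vep r_1^5.
\end{equation}
Hence a particle $k\notin\{i,j\}$ satisfies
\begin{equation}\label{eq:straight}
|p_k-p_k^-|\le r_1^3,\qquad|x_k-\bar x_k|\le r_1^2,
\end{equation}
as long as it is in $\mathcal B(t)$ and $t\le t^\sharp$.

For the pair, write $a=a^-$, $w=w^-$, $e=w/|w|$, and
\[
x_i(t)-x_j(t)=aX(r),\qquad t=t_*+ar/|w|.
\]
The times $\pm\tau$ correspond to $|r|\geq1/\vep$. As long as $|p_i|,|p_j|\le\cs$ and $t\le t^\sharp$, the function $X$ solves the equation of Lemma~\ref{lem:scat}. There $a\Gamma$ is $z^-$ plus the twice-integrated difference of the residual forces. By \eqref{eq:scales}, \eqref{eq:res}, and $\Wc$, the lemma applies with $\delta=r_1^2$. It gives
\[
p_i-p_j=|w|\big(\dot X_{\zeta,e}+O(\delta)\big),
\]
while $p_i+p_j$ changes by at most $r_1^3$. Since $|\dot X_{\zeta,e}|\le1$ and the incoming momenta lie in \eqref{eq:supp}, we get $|p_i|,|p_j|\le2\cs/5$. So the restriction on the momenta is never active. Integrating once more, we obtain
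\begin{equation}\label{eq:pair}
|x_k-\bar x_k|\le C(a+\delta\cs\tau)\le r_1/10,\qquad k\in\{i,j\},\ t\le t^\sharp.
\end{equation}

Suppose that an encounter between $k$ and $l$ occurs at time $t^\sharp$. Then $l\in\Nc$, and $l$ is within $r_1/2$ of $\mathcal B(t^\sharp)$. So $l$ has spent a time at most $r_1/(196\cs)$ outside the ball. By \eqref{eq:straight} and \eqref{eq:pair}, both $k$ and $l$ are within $r_1/5$ of their paths $\bar x_k$ and $\bar x_l$. These paths are $r_1$ apart, which is a contradiction. Thus \eqref{eq:res}--\eqref{eq:pair} hold up to time $\tau$.

By Lemma~\ref{lem:scat}, $p_k^+=p_k'+O(\cs\delta)$ for $k\in\{i,j\}$, and $a^+=a(1+O(\delta))$. Together with \eqref{eq:pair}, this puts $y_i^+$ and $y_j^+$ within $10\cs$ of $y_j^-$, so that $i,j\in\Jc^+$. For the other particles that start within $10\cs\tau$ of $x_Q$, \eqref{eq:straight} shows that $y_k^+$ and $x_k(0)$ are within $r_1/2$ of $y_k^-$. The assertions on $\Ic^\pm$ and $\bar p_k^\pm$ follow.

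It remains to prove \eqref{eq:CC}. If $G$ denotes the total relative force on the pair, then
\[
z^+(t)=z^-(t)+\int_{-\tau}^\tau(t-t')G(t')\,dt'.
\]
By \eqref{eq:res} and Lemma~\ref{lem:scat},
\[
z^-/a=\zeta+re+O(\delta\jp{r}),\qquad z^+/a=\zeta'+r\omega+O(\delta\jp{r}).
\]
So only bounded $r$ contribute to either count, and these correspond to $|t-t_*|\le1/R$. Recall that $\omega(\zeta+re,e)=\omega(\zeta,e)$. We obtain
\begin{align*}
a^{d-1}|w|\,\Cc_{ij}^-&\le\Xi(p_i',p_j')\int_\R\psi(\zeta+re)\,dr+R^{O(1)}\delta,\\
a^{d-1}|w|\,\Cc_{ij}^+&\geq\Xi(p_i',p_j')\int_\R\psi(\zeta'+r\omega)\,dr-R^{O(1)}\delta.
\end{align*}
The two integrals are equal, because $\psi$ is radial and the two asymptotes are equidistant from the origin. Since $\Omega_{ij}^-=\vep^{1-d}$ and $R^{O(1)}\delta\le r_1$, this proves \eqref{eq:CC}.
\end{proof}

\subsection{Counting the collisions twice}\label{ssec:count}
\begin{proof}[Proof of Proposition~\ref{prop:coll}]
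By Lemmas~\ref{lem:good} and \ref{lem:dyn}(a),
\begin{equation}\label{eq:s0}
\E\,U(f^0;\Tc\Xi)\preceq\E\,U(f^-;\Tc\Xi),\qquad\E\,U(f^+;\Xi)\preceq\E\,U(f^0;\Xi).
\end{equation}
Let $\Gc'$ be the event that (G1) and (G3) hold and that (G4) holds for the particles of $\Nc\setminus\Jc^-$. It contains $\Gc$ and depends only on the frozen data at time $-\tau$. Define
\[
Y^-\coloneqq\indic_{\Gc'\cap\Wc}\frac{\Theta(f^-)}{R^d}\sum_{i\neq j\in\Jc^-}\Cc_{ij}^-\indic_{\Kc_{ij}},\qquad Y^+\coloneqq\frac{\Theta(f^+)}{R^d}\sum_{i\neq j\in\Jc^+}\Cc_{ij}^+.
\]
We show in three steps that
\begin{equation}\label{eq:chain}
\E\,U(f^-;\Tc\Xi)\preceq\E Y^-\preceq\E Y^+\preceq\E\,U(f^+;\Xi).
\end{equation}
Together with \eqref{eq:s0}, this gives \eqref{eq:goal}.

\emph{Step 1: the incoming count.} Fix frozen data in $\Gc'$ and noise in $\Wc$. The remaining separation conditions in $\Kc_{ij}$ concern at most $n^4$ pairs $\{k,l\}\neq\{i,j\}$, each with a member in $\Jc^-$.

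Suppose that such a pair has a member $k\in\Jc^-\setminus\{i,j\}$. Shifting $y_k$ by $\tau h$ adds $(t+\tau)h$ to $\bar x_k$, and it changes neither $\Omega_{ij}^-$ nor the other paths. Otherwise, exactly one member is in $\{i,j\}$, and we shift $y_i$ and $y_j$ together by $\tau h$. This leaves $z^-$, $w^-$, $t_*$, $\zeta$, and $\Omega_{ij}^-$ unchanged, and it adds $(t+\tau)h$ to both paths \eqref{eq:broken}.

In either case, (G3) and Lemma~\ref{lem:miss} show that the offending shifts have measure at most $r_0^{-O(1)}r_1$. The same is true for the conditions $\dist(y_k,\partial Q)\geq r_1$. By Fubini's theorem and Lemma~\ref{lem:chaos}(i), imposing all these conditions lowers the mean of $\Cc_{ij}^-$ by at most $r_0^{-O(1)}r_1\le R^{-d-1}$. The condition $\dist(y_j,\partial Q)\geq20\cs$ excludes a fraction $O(\cs/R)$ of $Q$. By Lemma~\ref{lem:chaos}(ii),
\[
\Av\big(\Cc_{ij}^-\indic_{\Kc_{ij}}\big)\geq R^{-d}\big(\Tc\Xi(\bar p_i^-,\bar p_j^-)-C\cs/R\big).
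\]
The noise increments on $[-\tau,\tau]$ are independent of the state at time $-\tau$. So Lemmas~\ref{lem:chaos}(iii) and \ref{lem:good} give the first relation in \eqref{eq:chain}.

\emph{Step 2: comparison of the counts.} Consider a nonzero term of $Y^-$. By Lemma~\ref{lem:dyn}(b), $f^+$ is obtained from $f^-$ by moving two atoms of mass $R^{-d}$ arbitrarily and the others by $O(R/\tau)$. Hence $\Theta(f^-)\le\Theta(f^+)+C/R$. With \eqref{eq:CC}, this gives
\[
Y^-\le Y^++\frac{\indic^-}{R^d}\sum_{i\neq j\in\Jc^-}\Big(\frac CR\,\Cc_{ij}^-+r_1\Omega_{ij}^-\Big).
\]
The expectation of the last term is negligible by Lemma~\ref{lem:chaos}.

\emph{Step 3: the outgoing count.} The noise is not independent of the state $Z^+$ at time $\tau$, but it is nearly so. Let $D_Q$ be the relative entropy, with respect to Wiener measure, of the conditional law given $Z^+$ of the increments of $(B_k)_{k\in\Jc^+}$.

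The sets $\Jc^+$ of different cells are disjoint and are determined by $Z^+$. Relative entropy with respect to a product measure is superadditive. By \eqref{eq:mi},
\[
\sum_Q\E D_Q\le\Hc(F_N^{-\tau})-\Hc(F_N^\tau)+CN\tau/L.
\]
The entropy differences telescope when we average over the central time. By \eqref{eq:apriori}, the average of $\E D_Q$ over $(t,Q)$ is at most $CR^d\tau/L$.

Let $\E'$ denote expectation when the noise is replaced by a copy independent of $Z^+$. We have $0\le Y^+\le Y_{\max}\coloneqq R^{O(1)}\vep^{1-d}$. Apply the entropy inequality to $Y^+/(RY_{\max})$, conditionally on $Z^+$. Since $e^q\le1+(1+1/R)q$ for $0\le q\le1/R$, we obtain
\[
\E Y^+\le(1+1/R)\,\E'Y^++RY_{\max}\,\E D_Q.
\]
The average of the last term is at most $R^{O(1)}\tau\,\Kn$, which is negligible by \eqref{eq:scales}. This is where we use that the mean free time tends to zero. Finally, Lemma~\ref{lem:chaos}(ii) and (iii) give $\E'Y^+\preceq\E\,U(f^+;\Xi)\le2K^2$. This proves the last relation in \eqref{eq:chain}.
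\end{proof}

\subsection{Identification of the local distributions}
From now on we return to the macroscopic variables.

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
We may assume that $T$ is an integer. Let $\pi_N$ be the law of $f_Q^t$ when $(t,Q)$ is chosen uniformly. By \eqref{eq:apriori}, the mean of $\int(1+\phi)\,df$ under $\pi_N$ is bounded. So $(\pi_N)$ is tight, and under any limit point $\pi$ we have $\int\jp{p}^2\,df<\infty$ almost surely. It suffices to show that $\pi(\mathcal M)=1$.

Let $\Xi=\chi(p+p_*,|w|)Y_k(w/|w|)$, where $k\geq1$ and $\chi$ is Lipschitz with compact support in $\{|w|>0\}$. By Proposition~\ref{prop:coll} and \eqref{eq:eig},
\[
(1-\lambda_k)\int\Theta(f)\Big(\iint\Xi\,df\,df\Big)d\pi(f)=0
\]
for every $K$ and every weight $\Theta$. Hence $\iint\Xi\,df\,df=0$ almost surely. Letting $\Xi$ run through a countable dense family, we see that $f\otimes f$ is almost surely invariant under rotations of $w$ at fixed $p+p_*$.

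We conclude by a classical Fourier argument. If $f\neq0$, then $\varphi=\log\hat f$ is $C^2$ near the origin, and $\varphi(k+l)+\varphi(k-l)$ is radial in $l$. Hence $\nabla^2\varphi(k)$ is a multiple of the identity for each $k$. Since $d\geq2$, this multiple is constant. So $\hat f$ agrees near the origin with the Fourier transform of a Maxwellian. A Maxwellian is determined by its moments, and therefore $f\in\mathcal M$.
\end{proof}

\section{Modulated free energy and commutator estimates}\label{sec:ME}
For the rest of the article, we work under the assumptions of Theorem~\ref{thm:main}. In case (i), set $\ms(t)\coloneqq1$. In case (ii), let $\ms(t)$ be the $C^3$ norm in \eqref{eq:decay}. In both cases the solution is bounded in $C^3$, and $\rho$ and $\theta$ are bounded below. All constants below are independent of time.

\subsection{Relative entropy}
Let $\beta\coloneqq1/\theta$. We adapt \eqref{eq:M} to the kinetic energy $\phi$ by setting
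\[
\tilde M\coloneqq\frac\rho{(2\pi\theta)^{d/2}}\exp\Big(-\beta\big(\phi(p)-u\cdot p+\tfrac12|u|^2\big)\Big).
\]
Then $\tilde M=M$ for $|p|\le\cs$. Let $a_0\coloneqq\frac12\inf\beta$. By \eqref{eq:phiprop} and \eqref{eq:c}, uniformly in $(t,x)$,
\begin{equation}\label{eq:tails}
\int\jp{p}^6e^{a_0\phi}\tilde M\,dp\le C,\qquad\int_{|p|>\cs/10}\jp{p}^6e^{a_0\phi}\tilde M\,dp\le e^{-\cs^2/C}\le N^{-3}.
\end{equation}
Define
\[
\hat M\coloneqq\tilde M/\|\tilde M\|_{L^1},\qquad H(t)\coloneqq\frac1N\KL\big(F_N^t\,\big|\,(\hat M^t)^{\otimes N}\big).
\]
The entropy inequality and \eqref{eq:tails} give
\begin{equation}\label{eq:fast}
\frac1N\E\sum_i(1+\phi(p_i))\indic_{|p_i|>\cs/10}\le C(H+N^{-1}).
\end{equation}
For $b\geq1$, let $\Lambda_b(X)\coloneqq\min\{|X|^2,|X|/b\}$.

\begin{lemma}\label{lem:LD}
Let $|h(x,p)|\le b(1+\phi(p))$ and $|h(x,p)|\le C\jp{p}^3$. Partition $\T^d$ into cubes $q$ of side $r$, and set
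\[
X_q\coloneqq\frac1{N|q|}\sum_{x_i\in q}h(x_i,p_i)-\frac1{|q|}\int_{q\times\R^d}h\hat M.
\]
Then, with $C$ independent of $b$,
\[
\E\sum_q|q|\Lambda_b(X_q)\le C\Big(H+\frac{\log N}{Nr^d}\Big).
\]
\end{lemma}
\begin{proof}
Let $a(x)$ be equal to a constant $a_q$ on each $q$, with $|a_q|\le a_0/b$. By \eqref{eq:tails},
\[
\log\int e^{ah}\hat M\le\int ah\hat M+C_2\sum_q|q|a_q^2.
\]
So $\exp\big(N\sum_q|q|(a_qX_q-C_2a_q^2)\big)$ has mean at most one under $\hat M^{\otimes N}$.

Let each $a_q$ range over $0$ and the numbers $\pm2^{-k}a_0/b$, $0\le k\le\log_2N$. There are at most $N^{r^{-d}}$ choices of $a$. Taking $a_q$ of the sign of $X_q$ and as large as possible subject to $|a_q|\le|X_q|/(2C_2)$, we see that
\[
\max_{a_q}\,(a_qX_q-C_2a_q^2)\geq C^{-1}\Lambda_b(X_q)-N^{-2}.
\]
Bound the exponential of the maximum by the sum of the exponentials, and apply the entropy inequality.
\end{proof}

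\subsection{The weighted modulated energy}
Let
\[
\mu\coloneqq\frac1N\sum_i\delta_{x_i},\qquad\nu\coloneqq\mu-\rho,\qquad j\coloneqq\frac1N\sum_i(v_i-u(x_i))\delta_{x_i}.
\]
We define
\[
\Fs\coloneqq\frac12\iint_{x\neq y}\mathsf G(x,y)\,d\nu(x)\,d\nu(y),\qquad\mathsf G(x,y)\coloneqq\sqrt{\beta(x)\beta(y)}\,\g(x-y).
\]
Fix a dyadic number $\eta$ comparable to $N^{-1/(2d)}$. After decreasing $\kappa_0$, we have
\begin{equation}\label{eq:eta}
\eta^{d-s}+\frac{\log N}{N\eta^d}+\frac RL\le\frac1R.
\end{equation}
In this section, sums over $r$ and $r'$ run over the dyadic numbers in $[\eta,1]$, and $E_r$ denotes averaging over the dyadic cubes of side $r$. For a constant $K_0$, set
\[
\mathsf S\coloneqq\iint_{0<|x-y|\le\eta}|x-y|^{-s}\,d\mu\,d\mu,\qquad\mathsf D\coloneqq\sum_rr^{d-s}\int(E_r\mu)^2\,\indic_{E_r\mu>K_0}\,dx.
\]

\begin{lemma}\label{lem:coer}
If $K_0$ is large enough, then $\mathsf S+\mathsf D\le C(\Fs+C/R)$.
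\end{lemma}
\begin{proof}
Let $\tilde\nu=\sqrt\beta\,\nu$, and split the integral \eqref{eq:g} at $t=\eta^2$. The kernel $\int_0^{\eta^2}\mathsf p_t\,t^{\frac{d-s}2-1}dt$ is nonnegative, has integral $C\eta^{d-s}$, and is at least $C^{-1}|x|^{-s}$ for $|x|\le\eta$. The part $t>\eta^2$ is bounded by $C\eta^{-s}$, so restoring the diagonal there costs $C\eta^{-s}/N$. By \eqref{eq:eta} and the semigroup property,
\[
C(\Fs+C/R)\geq\mathsf S+\int_{\eta^2}^\infty\big\|\mathsf p_{t/2}\ast\tilde\nu-\tilde\nu(\T^d)\big\|_{L^2}^2\,t^{\frac{d-s}2-1}\,dt.
\]
For $r^2\le t\le2r^2$, we have the pointwise bound $\mathsf p_{t/2}\ast\tilde\nu-\tilde\nu(\T^d)\geq C^{-1}E_r\mu-C$. This is at least $(2C)^{-1}E_r\mu$ where $E_r\mu>K_0$. Summing over $r$ concludes.
\end{proof}

We define the modulated free energy by
\[
\Fc(t)\coloneqq H(t)+\E\Fs(t)+C_*/R.
\]
By Lemma~\ref{lem:coer}, we can choose $C_*$ so that
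\begin{equation}\label{eq:coer}
H+\E\mathsf S+\E\mathsf D+R^{-1}\le C\Fc.
\end{equation}

\subsection{The commutator estimate}
It is essential that the constant in the next estimate be linear in $\cs$.

\begin{prop}\label{prop:comm}
Let $|k(x,y)|\le|x-y|^{-s}$ and $|\nabla k(x,y)|\le|x-y|^{-s-1}$. If $\alpha$ is $\nu$ or a component of $j$, then
\[
\E\Big|\iint_{x\neq y}k(x,y)\,d\alpha(x)\,d\nu(y)\Big|\le C\cs\,\Fc.
\]
\end{prop}
\begin{proof}
Write $k=k_<+\sum_rk_r$. Here $k_<$ is supported in $|x-y|\le\eta$ and satisfies $|k_<|\le|k|$. The kernel $k_r$ is supported in $r/2\le|x-y|\le2r$, is bounded by $Cr^{-s}$, and is $Cr^{-s-1}$-Lipschitz. Since $|\alpha|\le C\cs(\mu+1)$ and $|\nu|\le C(\mu+1)$, the kernel $k_<$ contributes at most $C\cs(\mathsf S+\eta^{d-s})$.

Let $k_r^{r'}=(E_{r'}\otimes E_{r'})k_r$, and write
\[
k_r=k_r^r+\sum_{r'<r}\big(k_r^{r'}-k_r^{2r'}\big)+\big(k_r-k_r^\eta\big).
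\]
All these kernels are supported in $|x-y|\le Cr$. The term of index $r'\le r$ is constant on products of dyadic cubes of side $r'$ and is bounded by $Cr'r^{-s-1}$. By Schur's test, it contributes at most
\[
Cr'r^{d-s-1}\|E_{r'}\alpha\|_{L^2}\|E_{r'}\nu\|_{L^2}.
\]
In the same way, the last term contributes at most $C\cs\,\eta\,r^{d-s-1}\|E_\eta\mu+1\|_{L^2}^2$. Since $d-s<1$, we can sum over $r\geq r'$. We obtain
\[
\Big|\iint_{x\neq y}k\,d\alpha\,d\nu\Big|\le C\sum_rr^{d-s}\int\big(\cs|E_r\nu|^2+\cs^{-1}|E_r\alpha|^2\big)\,dx+C\cs(\mathsf S+\mathsf D+\eta^{d-s}).
\]
Where $E_r\mu>K_0$, the integrand is at most $C\cs(E_r\mu)^2$, and the contribution is at most $C\cs\,\mathsf D$. Elsewhere, $|E_r\nu|\le C$ and $|E_r\alpha|\le C\cs$, so the integrand is at most $C\cs\big(\Lambda_1(E_r\nu)+\Lambda_1(E_r\alpha)\big)$.

We now apply Lemma~\ref{lem:LD} with $h=1$ and with $h=v(p)-u(x)$. Their integrals in $p$ against $\hat M$ are $\rho+O(N^{-3})$ and $0$, respectively. The claim follows from \eqref{eq:eta}, \eqref{eq:coer}, and $\sum_rr^{d-s}\le C$.
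\end{proof}

\section{Evolution of the modulated free energy}\label{sec:ev}
Let $\As$ be the relative error made by $\tilde M$ in the Vlasov--Fokker--Planck equation:
\[
\As\coloneqq\frac1{\tilde M}\Big(-\partial_t\tilde M-v\cdot\nabla_x\tilde M+(\nabla\g\ast\rho)\cdot\nabla_p\tilde M+\dv_p\big(\gamma v\tilde M+\sigma_N\nabla_p\tilde M\big)\Big).
\]
By \eqref{eq:ER} and \eqref{eq:phiprop},
\begin{equation}\label{eq:Abd}
|\As|\le C\ms\,\cs\,(1+\phi).
\end{equation}
In case (ii), this uses that $\As$ vanishes at the equilibrium $(1,0,\sigma/\gamma)$.

For $|p|\le\cs$, put $\xi=p-u$ and $D=\partial_t+p\cdot\nabla_x$. Then
\[
D\log\tilde M=\frac{D\rho}\rho+\beta\,\xi\cdot Du+\frac{D\theta}\theta\Big(\frac{\beta|\xi|^2}2-\frac d2\Big).
\]
Substituting \eqref{eq:ER}, we find that $\As=\As_0+O(\cs^2|\sigma_N-\sigma|)$ on this set, where
\begin{equation}\label{eq:A0}
\As_0\coloneqq-\beta\,\nabla u:(\xi\otimes\xi)^\circ-\frac{\beta^2}2\,\nabla\theta\cdot\xi\,\big(|\xi|^2-(d+2)\theta\big).
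\end{equation}

\begin{lemma}\label{lem:ev}
We have
\[
\Fc(t)\le\Fc(0)+\int_0^t\Big(C\ms\,\cs\,\Fc+\frac1N\E\sum_i\As(x_i,p_i)\Big)\,dt'.
\]
\end{lemma}
\begin{proof}
We have $\partial_t\nu=-\dv(u\nu+j)$. Hence, along each trajectory,
\[
\frac d{dt}\Fs=\iint_{x\neq y}\nabla_x\mathsf G\cdot dj(x)\,d\nu(y)+\frac12\iint_{x\neq y}k_0\,d\nu\,d\nu,
\]
where $k_0\coloneqq\big(\partial_t+u(x)\cdot\nabla_x+u(y)\cdot\nabla_y\big)\mathsf G$. Integrals of $\nabla\g$ against smooth densities are principal values. The identity is justified by truncating $\g$ near the origin, since the positions remain distinct.

Next, apply It\^o's formula to $-\frac1N\sum_i\log\tilde M(x_i,p_i)$. Since $\nabla_p\log\tilde M=-\beta(v-u)$ is bounded, the stochastic integral is a martingale. The difference between the interaction force and $-\nabla\g\ast\rho$ contributes
\[
-\iint_{x\neq y}\beta(x)\nabla\g(x-y)\cdot dj(x)\,d\nu(y).
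\]
We add the two identities before taking expectations. The terms containing $j$ combine into $\iint_{x\neq y}k_1\cdot dj\,d\nu$, where
\[
k_1\coloneqq\nabla\sqrt\beta(x)\,\sqrt{\beta(y)}\,\g(x-y)+\sqrt{\beta(x)}\Big(\sqrt{\beta(y)}-\sqrt{\beta(x)}\Big)\nabla\g(x-y).
\]
Both $k_0$ and $k_1$ satisfy the hypothesis of Proposition~\ref{prop:comm} up to a factor $C\ms$. So their contributions are at most $C\ms\,\cs\,\Fc$ in expectation.

The remaining drift terms are the average over the particles of
\[
-\big(\partial_t+v\cdot\nabla_x-(\nabla\g\ast\rho+\gamma v)\cdot\nabla_p+\sigma_N\Delta_p\big)\log\tilde M.
\]
We add $1/N$ times \eqref{eq:ent}. By \eqref{eq:fisher} with $Y=-(\nabla_p\log\tilde M(x_i,p_i))_i$,
\[
-I(F_N)\le\E\sum_i\big(2\Delta_p\log\tilde M+|\nabla_p\log\tilde M|^2\big)(x_i,p_i).
\]
These terms add up to $\frac1N\E\sum_i\As$. Finally, replacing $\tilde M$ by $\hat M$ changes the values at times $0$ and $t$ by $\log\|\tilde M\|_{L^1}$. The time derivative of this quantity is $O(\ms N^{-3})$, by \eqref{eq:tails} and conservation of $\int\rho$. It is absorbed in $C\ms\,\cs\,\Fc$.
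\end{proof}

The term containing $\As$ is linear in the fluctuations, so the entropy inequality alone would bound it by $\sqrt H$. Proposition~\ref{prop:coll} removes the linear part.

\begin{prop}\label{prop:flux}
There is a function $\mathsf e\geq0$ such that
\[
\frac1N\E\sum_i\As(x_i,p_i)\le C\ms\,(\cs\,\Fc+\mathsf e),
\]
and the integral of $\mathsf e$ over any time interval of length at most one is at most $C\cs^4/R$.
\end{prop}
\begin{proof}
By \eqref{eq:Abd} and \eqref{eq:fast}, the particles with $|p_i|>\cs/10$ contribute at most $C\ms\,\cs\,\Fc$. Let $f_Q'$ be the restriction of $f_Q$ to $\{|p|\le\cs/10\}$. Let $\As_Q(p)$ and $M_Q(p)$ be the values of $\As_0$ and $M$ at the center of $Q$. We have $|\sigma_N-\sigma|\le2\ms/R$ in both cases of Theorem~\ref{thm:main}. By \eqref{eq:eta}, the other particles therefore contribute
\[
\E\sum_Q|Q|\int\As_Q\,df_Q'+O(\ms\,\cs^3/R).
\]

Fix $Q$, and evaluate all hydrodynamic fields at its center. With $\xi_*=p_*-u$, Gaussian integration gives
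\begin{align*}
\int(w\otimes w)^\circ M_Q(p_*)\,dp_*&=\rho\,(\xi\otimes\xi)^\circ,\\
\int(w\otimes w)^\circ(\xi+\xi_*)M_Q(p_*)\,dp_*&=\frac{d-1}d\,\rho\,\xi\big(|\xi|^2-(d+2)\theta\big).
\end{align*}
Consider the symmetric cubic polynomial
\[
\Pi(p,p_*)\coloneqq-\frac1{2\rho}(w\otimes w)^\circ:\Big(\beta\nabla u+\frac{d\beta^2}{2(d-1)}\nabla\theta\otimes(\xi+\xi_*)\Big),
\]
whose coefficients are $O(\ms)$. It satisfies $2\int\Pi(\cdot,p_*)M_Q(p_*)\,dp_*=\As_Q$. It also satisfies $\Tc\Pi=\lambda_2\Pi$, by \eqref{eq:eig}. Since $\int\As_QM_Q\,dp=0$, we have
\begin{equation}\label{eq:quad}
\int\As_Q\,df_Q'=\iint\Pi\,df_Q'\,df_Q'-\iint\Pi\,d(f_Q'-M_Q)^{\otimes2}.
\end{equation}

Let $K=\sup\rho+2$ and $\Theta=\min\{1,(K-f_Q(\R^d))_+\}$. This is a weight. We split $\int\As_Q\,df_Q'$ according to $1=\Theta+(1-\Theta)$ and apply \eqref{eq:quad} to the first part. This leaves three terms.

\emph{The collision term.} Let $\chi$ be a $CR$-Lipschitz cutoff depending only on $|p|^2+|p_*|^2$ and $|w|$. We choose it with the support allowed for test functions, and equal to one when $|p|^2+|p_*|^2\le\cs^2/10$ and $|w|\geq2/R$. Then $\Pi\chi$ is $C\ms\,\cs^3$ times a test function, and $\Tc(\Pi\chi)=\lambda_2\Pi\chi$. Since $\lambda_2<1$, Proposition~\ref{prop:coll} gives
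\[
\sum_Q|Q|\,\Big|\E\,\Theta\iint\Pi\chi\,df_Q\,df_Q\Big|\le\ms\,\mathsf e,
\]
with $\mathsf e$ as in the statement. Moreover, $\phi\geq\cs^2/C$ for $|p|>\cs/10$, and so
\[
\Theta\,\Big|\iint\Pi\chi\,df_Q\,df_Q-\iint\Pi\,df_Q'\,df_Q'\Big|\le C\ms\,\cs\Big(R^{-2}+\int_{|p|>\cs/10}\phi\,df_Q\Big).
\]
By \eqref{eq:fast}, this error contributes at most $C\ms\,\cs\,\Fc$.

\emph{The quadratic term.} For multi-indices $|\alpha|\le3$, let $Y_\alpha=\int p^\alpha\,d(f_Q'-M_Q)$. Set
\[
\mathsf L_Q\coloneqq\Lambda_1\big(f_Q(\R^d)-\rho\big)+\sum_{|\alpha|\le2}\Lambda_1(Y_\alpha)+\sum_{|\alpha|=3}\Lambda_\cs(Y_\alpha).
\]
Apply Lemma~\ref{lem:LD} to $h=1$ and to $h=p^\alpha\indic_{|p|\le\cs/10}$. We may take $b=C$ for $|\alpha|\le2$ and $b=C\cs$ for $|\alpha|=3$. The centerings differ from those of the lemma by $O(R/L)$, and $N|Q|=R^d$. Hence
\begin{equation}\label{eq:LQ}
\E\sum_Q|Q|\,\mathsf L_Q\le C\Fc.
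\end{equation}
If $|X|\le b'$ and $b,b'\geq1$, then, distinguishing the cases $|Y|\geq1/b$ and $|Y|<1/b$,
\begin{equation}\label{eq:prod}
|XY|\le bb'\big(\Lambda_1(X)+\Lambda_b(Y)\big).
\end{equation}
The last integral in \eqref{eq:quad} is a combination of products $Y_\alpha Y_{\alpha'}$ with $|\alpha|+|\alpha'|\le3$. When $\Theta>0$, we have $|Y_0|\le C$, and $|Y_\alpha|\le C\cs$ for $|\alpha|=1$. We use \eqref{eq:prod} with $(b',b)=(C,\cs)$ if one index is zero, and with $(b',b)=(C\cs,1)$ otherwise. This gives
\[
\Theta\,\Big|\iint\Pi\,d(f_Q'-M_Q)^{\otimes2}\Big|\le C\ms\,\cs\,\mathsf L_Q.
\]

\emph{The dense cells.} If $\Theta<1$, then $f_Q(\R^d)-\rho\geq1$, and so $\mathsf L_Q\geq1$. Since $|Y|\le1+\cs\Lambda_\cs(Y)$,
\[
(1-\Theta)\Big|\int\As_Q\,df_Q'\Big|\le C\ms\,(1-\Theta)\sum_\alpha|Y_\alpha|\le C\ms\,\cs\,\mathsf L_Q.
\]
Summing over $Q$, using \eqref{eq:LQ}, and adding $\cs^3/R$ to $\mathsf e$ completes the proof.
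\end{proof}

\section{Gronwall argument}\label{sec:Gron}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\tilde M\geq M$, \eqref{eq:tails} gives $H(0)\le CN^{-3}$. By independence,
\[
\E\Fs(0)=-\frac1{2N}\iint\mathsf G\,\rho^0\otimes\rho^0=O(N^{-1}).
\]
Thus $\Fc(0)\le C/R$. By \eqref{eq:apriori}, $\Fc$ is locally bounded in time. Lemma~\ref{lem:ev} and Proposition~\ref{prop:flux} give
\[
\Fc(t)\le\frac CR+C\int_0^t\ms\,\mathsf e\,dt'+C\cs\int_0^t\ms\,\Fc\,dt'.
\]
Let $\mathsf M$ be the sum of the suprema of $\ms$ over the unit intervals that cover the time interval under consideration. It is at most $T+1$ in case (i), and it is finite by \eqref{eq:decay} in case (ii). Gronwall's lemma yields
\[
\sup_t\Fc(t)\le C(1+\mathsf M)\,\frac{\cs^4}R\,e^{C\mathsf M\cs}.
\]
Since $\cs\ll\log N$ and $R\geq N^\kappa$, the right-hand side is at most $CN^{-\kappa/2}$. By \eqref{eq:coer}, the same bound holds for $H$.

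The law $F_N^t$ is exchangeable, so superadditivity gives $\KL(F_{N,k}^t\,|\,(\hat M^t)^{\otimes k})\le2kH(t)$. By Pinsker's inequality and \eqref{eq:tails},
\[
\big\|F_{N,k}^t-(M^t)^{\otimes k}\big\|_{L^1}\le2\sqrt{kH(t)}+k\,\|\hat M^t-M^t\|_{L^1}\le C\sqrt k\,N^{-\kappa/4}.
\]
This proves both assertions.
\end{proof}

\end{document}
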